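\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Zz}{\mathbb Z}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Cz}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\Cr}{C_r^*}
\newcommand{\K}{\textup{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[On the reduced C*-algebras of graphs of free groups]{On the reduced C*-algebras of free groups, surface groups, and hyperbolic graphs of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

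\begin{abstract}
We classify the reduced C*-algebras of the hyperbolic groups that split as finite graphs of finitely generated free groups with cyclic edge groups: two of them are isomorphic if and only if they have the same \K-groups. Consequently, no free group of finite rank at least two, no closed hyperbolic surface group, and hence no torsion-free arithmetic Fuchsian group is determined by its reduced C*-algebra. For example, $\Cr(F_2)\cong\Cr(\langle a,b,c\mid a^2b^3c^5\rangle)$.
\end{abstract}

\maketitle

\section{Introduction}

A countable group $G$ is \emph{C*-superrigid} if it is determined up to isomorphism by its reduced C*-algebra $\Cr(G)$. Torsion-free abelian groups have this property \cite{Sch}, and this is one ingredient of the rigidity of C*-algebras from number fields. Bruce and Takeishi showed that $C_0(\mathbb A_K)\rtimes K^*$ determines the number field $K$ \cite{BT2}, by reducing to their theorem on the finite adeles \cite{BT1}. There, the fixed point $0$ gives the quotient $C^*(K^*)$, and the group $K^*$ modulo torsion is recovered from the unitaries of that quotient. If one passes from $\mathrm{GL}_1$ to $\mathrm{GL}_2$, and lets an arithmetic group $\Gamma$ act on the adelic plane or on an adelic quaternion algebra, then the corresponding quotient is $\Cr(\Gamma)$. The first torsion-free examples are the congruence subgroups of $\mathrm{SL}_2(\Zz)$, which are free of finite rank, and their quaternionic analogues, which are surface groups. This leads to a basic question on C*-rigidity: are these groups C*-superrigid?

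Pimsner and Voiculescu distinguished the algebras $\Cr(F_n)$ from one another by \K-theory \cite{PV}. C*-superrigidity is known for finitely generated torsion-free two-step nilpotent groups \cite{ER}, for free nilpotent groups \cite{Om}, and for certain amalgamated free products \cite{CI}. In the other direction, Hirshberg and Phillips proved an isomorphism theorem for infinite reduced free products \cite{HP}. Curda, Hua, and Slutsky recently found torsion-free groups that are not C*-superrigid, among them $F_\infty$ \cite{CHS}. Their examples have infinitely many free factors. As far as we know, the question has remained open for free groups of finite rank and for surface groups.

Let $\cC$ be the class of non-cyclic word-hyperbolic groups that are fundamental groups of finite graphs of finitely generated free groups with trivial or infinite cyclic edge groups. It contains $F_n$ for $2\le n<\infty$ and the fundamental groups of all closed hyperbolic surfaces. Our main result (Theorem~\ref{thm:main}) is that, for $G,G'\in\cC$,
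\[
\Cr(G)\cong\Cr(G')\iff \K_*(\Cr(G))\cong\K_*(\Cr(G'))\iff H_*(G,\Zz)\cong H_*(G',\Zz).
\]
Thus \K-theory classifies this family of non-nuclear C*-algebras, and each of them remembers only the homology of its group. For instance,
\[
\Cr(F_2)\cong\Cr(\langle a,b,c\mid a^2b^3c^5\rangle)\qquad\text{and}\qquad \Cr(\pi_1\Sigma_g)\cong\Cr(\pi_1\Sigma_2*F_{2g-4}),
\]
where $\Sigma_g$ is the closed orientable surface of genus $g\ge2$. Every torsion-free lattice in $\mathrm{PSL}_2(\Rz)$ shares its reduced C*-algebra with infinitely many torsion-free hyperbolic one-relator groups (Corollary~\ref{cor:main}). We also show that two nontrivial elements of $F_n$ that are not proper powers lie in the same orbit of $\mathrm{Aut}(\Cr(F_n))$ if and only if their images in $\Zz^n$ lie in the same orbit of $\mathrm{GL}_n(\Zz)$ (Theorem~\ref{thm:words}). These results concern the group C*-algebras; we make no claim about the adelic crossed products for $\mathrm{GL}_2$ themselves.

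Several ideas come from earlier work. We move free generators along trace-preserving flows built from $\ell^2$-cocycles, so that a long word is multiplied by a prescribed unitary while the generators hardly move. To the best of our knowledge this mechanism originates in the recent solution of the free group factor problem \cite{OAI}. We claim no originality for it, although no result of \cite{OAI} is used. Trace-preserving polynomial derivations of semicircular systems were exponentiated by Voiculescu \cite{V2}, and isomorphisms given by noncommutative power series occur in \cite{GS}. Absorbing a free factor by an intertwining argument follows \cite{HP}, and acyclic free factors are used in \cite{CHS}. The new ingredients are a flow theorem for derivations with exponential decay (Theorem~\ref{thm:flow}), a spectral gap that lets us move words exactly (Lemma~\ref{lem:gap}), and an absorption theorem in finite rank that preserves prescribed cyclic subgroups (Theorem~\ref{thm:absorb}).

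Section~\ref{sec:prelim} fixes notation and collects preliminaries. The flows are constructed in Section~\ref{sec:flows}, and the absorption theorem is proved in Section~\ref{sec:absorb}. The classification is in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

For a countable group $G$ we regard $G\subseteq\Cz G\subseteq\Cr(G)\subseteq L(G)\subseteq\ell^2(G)$. We write $\xi=\sum_g\xi(g)g$ and $\tau(\xi)=\xi(1)$. The operator norm is $\|\cdot\|$, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the $\ell^1$- and $\ell^2$-norms of the coefficients. Since $\tau$ is faithful, a trace-preserving *-homomorphism between *-subalgebras of reduced group C*-algebras is isometric. \emph{All isomorphisms and automorphisms that we construct preserve $\tau$}, and we use this without comment. We write $a\sim b$ if $a$ and $b$ are unitarily conjugate, and $U_0$ for the identity component of a unitary group.

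For graphs of groups we follow \cite{Serre}. An oriented edge $e$ has reverse $\bar e$ and terminal vertex $v(e)$.

\begin{lemma}\label{lem:graph}
Consider two graphs of groups with the same finite connected graph and the same edge groups $G_e$, with embeddings $j_e\colon G_e\to G_{v(e)}$ and $j'_e\colon G_e\to G'_{v(e)}$. Suppose there are trace-preserving isomorphisms $\theta_v\colon\Cr(G_v)\to\Cr(G'_v)$ and unitaries $u_e\in\Cr(G'_{v(e)})$ with $\theta_{v(e)}\circ j_e=\Ad u_e\circ j'_e$. Then the two fundamental groups have isomorphic reduced C*-algebras.
\end{lemma}

\begin{proof}
Let $t_e$ be the edge letters, so that $t_{\bar e}=t_e^{-1}$ and $t_ej_e(c)t_e^{-1}=j_{\bar e}(c)$. The first algebra is densely spanned by the words $a_0t_{e_1}a_1\cdots t_{e_l}a_l$, where $e_1,\dots,e_l$ is a loop at the base vertex and each $a_i$ lies in the appropriate vertex algebra. By the normal form theorem, such a word has trace zero if $l\ge1$ and $a_i$ is orthogonal to $j_{e_i}(G_{e_i})$ whenever $e_{i+1}=\bar e_i$. Splitting off the conditional expectations onto the edge algebras, we see by induction on $l$ that this rule determines the trace of every word.

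The elements $\theta_v(a)$ and $u_{\bar e}t'_eu_e^*$ satisfy the same relations and the same rule, and the words in them densely span the second algebra. So $a\mapsto\theta_v(a)$, $t_e\mapsto u_{\bar e}t'_eu_e^*$ preserves traces and extends to an isomorphism.
\end{proof}

This formula gives two special cases. An automorphism of $\Cr(G_1)$ that fixes a subgroup $E$ pointwise extends to $\Cr(G_1*_EG_2)$ by the identity on $G_2$. Also, for any unitary $v\in\Cr(G_1)$, an automorphism of $\Cr(G_1)$ extends to $\Cr(G_1*G_2)$ by $\Ad v$ on $G_2$.

Now let $F$ be a free group with a finite basis $X$. Let $P_r$ be the projection of $\ell^2(F)$ onto the span of the reduced words of length $r$. Haagerup's inequality \cite{Haa} states that $\|P_r\xi\|\le(r+1)\|P_r\xi\|_2$.

\begin{definition}
For $\rho>0$, let $\cA_\rho(F)\subseteq\Cr(F)$ be the Banach space defined by the norm
\[
\|\xi\|_{(\rho)}:=\sum_{r\ge0}e^{\rho r}\|P_r\xi\|_2 .
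\]
The elements of $\cA(F):=\bigcup_{\rho>0}\cA_\rho(F)$ are called \emph{analytic}. Those with real coefficients form $\cA_\Rz(F)$.
\end{definition}

Say that $f\in\Cz F$ has degree at most $d$ if it is supported on words of length at most $d$. In that case $\|f\|\le(d+1)^2\|f\|_2$ and $\|f\|_{(\rho)}\le(d+1)e^{\rho d}\|f\|_2$. Hence $\xi$ is analytic if and only if
\begin{equation}\label{eq:analytic}
\xi=\sum_jf_j\quad\text{with}\quad \deg f_j\le d_j\quad\text{and}\quad\sum_je^{\rho d_j}\|f_j\|<\infty\quad\text{for some }\rho>0,
\end{equation}
and here $\|f_j\|$ may be replaced by $\|f_j\|_2$. The same estimates show that $\cA(F)$ is a *-algebra, with continuous multiplication $\cA_\rho\times\cA_\rho\to\cA_{\rho/2}$. They also show that an inclusion $F\subseteq F'$ of finitely generated free groups maps each $\cA_\rho(F)$ continuously into some $\cA_{\rho'}(F')$.

\begin{lemma}\label{lem:analytic}
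\begin{enumerate}
\item If $\xi\in M_k(\cA(F))$, $\|\xi\|<1$, and $(c_l)$ is a bounded scalar sequence, then $\sum_lc_l\xi^l\in M_k(\cA(F))$.
\item Every $g\in[F,F]$ is a finite product of unitaries $e^{iS}$ with $S=S^*\in\cA(F)$ and $\tau(S)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\xi=\sum_jf_j$, where $f_0$ is a long truncation of $\xi$ and the other $f_j$ are the remaining homogeneous parts. Then $\sum_j\|f_j\|<1$, so $\sum_je^{\rho d_j}\|f_j\|<1$ for small $\rho>0$. Expanding the powers $\xi^l$ gives a representation as in \eqref{eq:analytic}.

(2) The algebra $\Cr(F)$ has stable rank one \cite{DHR}, so a unitary with trivial $\K_1$-class lies in $U_0$ \cite{Rie}. Thus $g$ is a product of exponentials. Approximate their exponents by self-adjoint $S_j\in\Cz F$. Then $g=e^{iS_1}\cdots e^{iS_l}v$ with $\|v-1\|<1$. By (1), each $e^{iS_j}=(e^{iS_j/N})^N$ is analytic, hence so are $v$ and $\log v$. Subtracting traces, we find that $g$ is a product of the required kind times a scalar $e^{2\pi i\theta}$.

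Since $\K_0(\Cr(F))=\Zz[1]$ by \cite{PV}, the de la Harpe--Skandalis determinant \cite{dlHS} is a homomorphism $\bigcup_kU_0(M_k(\Cr(F)))\to\Rz/\Zz$ that sends $e^{iS}$ to $\tau(S)/2\pi$. It vanishes on $g$, because $\mathrm{diag}(uvu^*v^*,1,1)$ is the commutator of $\mathrm{diag}(u,u^*,1)$ and $\mathrm{diag}(v,1,v^*)$. Hence $\theta\in\Zz$.
\end{proof}

\section{Flows from cocycles}\label{sec:flows}

\begin{theorem}\label{thm:flow}
Let $F$ be a finitely generated free group. Let $\zeta\colon F\to\cA(F)$ satisfy
\[
\zeta_{gh}=\zeta_g+g\zeta_hg^{-1},\qquad \zeta_g^*=\zeta_g,\qquad \tau(\zeta_gg)=0\qquad(g,h\in F).
\]
Then there is a one-parameter group $(\alpha_t)_{t\in\Rz}$ of automorphisms of $\Cr(F)$ such that
$\frac{d}{dt}\alpha_t(g)=\alpha_t(i\zeta_gg)$ in norm for all $g\in F$. If $F\subseteq F'$ and $\zeta'$ is such a map on $F'$ extending $\zeta$, then the flow of $\zeta'$ extends that of $\zeta$.
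\end{theorem}

\begin{proof}
The formula $\delta(g):=i\zeta_gg$ defines a *-derivation $\delta\colon\Cz F\to\cA(F)$ with $\tau\circ\delta=0$. Let $\delta_r$ be the *-derivation of $\Cz F$ with $\delta_r(x)=i(P_r\zeta_x)x$ for $x\in X$. For a reduced word $g$ of length $l$,
\begin{equation}\label{eq:leibniz}
\delta_r(g)=i\sum_{j=1}^l\pm\, u_j(P_r\zeta_{x_j})v_j .
\end{equation}
Here $x_j^{\pm1}$ is the $j$th letter of $g$, and $g=u_jv_j$ is cut just before this letter if the sign is $+$, and just after it otherwise. Clearly $\delta=\sum_r\delta_r$.

We first show that $\tau\circ\delta_r=0$. For any derivation $d\colon\Cz F\to\Cr(F)$, the Leibniz rule gives $\tau(d(gh))=\tau(d(hg))$, so $\tau\circ d$ is a class function. Thus we may assume that $g$ is cyclically reduced. Then every $v_ju_j$ has length $l$, so $\tau(\delta_r(g))=0$ for $r\ne l$. It follows that $\tau(\delta_l(g))=\tau(\delta(g))=0$ as well.

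Consequently, $\delta_r$ is skew-symmetric on $\Cz F\subseteq\ell^2(F)$. It raises lengths by at most $r$, so it also lowers them by at most $r$. With $c_r:=\sum_{x\in X}\|P_r\zeta_x\|_2$, we claim that
\begin{equation}\label{eq:block}
\|P_m\delta_rP_l\|_{B(\ell^2(F))}\le2l(r+1)c_r .
\end{equation}
This is clear for $r=0$, so let $r\ge1$. By skew-symmetry we may assume that $m\ge l$. By \eqref{eq:leibniz}, $P_m\delta_rP_l$ is a sum of $2l$ operators for each $x\in X$. Each of them restricts to a set of words of length $l$, cuts these as $uv$ at a fixed position, and sends $uv$ to $\pm iP_m(u(P_r\zeta_x)v)$.

Let $z$ have length $r$, and suppose $uzv$ has length $m$. The word $z$ cannot cancel completely against $u$ and $v$, since then $m\le l-r$. So there are factorisations without cancellation
\[
u=u'p,\qquad z=p^{-1}z'q^{-1},\qquad v=qv',\qquad uzv=u'z'v'.
\]
There are at most $r+1$ choices for the length of $p$, and this length determines the lengths of $q,u',z',v'$. For one such choice, the contribution to the coefficient of $u'z'v'$ in the image of $\xi$ is at most
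\[
\sum_{p,q}|\xi(u'pqv')|\,|\zeta_x(p^{-1}z'q^{-1})|
\]
in modulus, where only products without cancellation occur. By the Cauchy--Schwarz inequality, the resulting vector has $\ell^2$-norm at most $\|\xi\|_2\|P_r\zeta_x\|_2$. This proves \eqref{eq:block}.

Choose $\rho_0>0$ such that $C:=1+\sum_r2(r+1)(2r+1)e^{\rho_0r}c_r$ is finite. For $0<\rho<\rho+\sigma\le\rho_0$, \eqref{eq:block} gives
\[
\|\delta\xi\|_{(\rho)}\le C\sum_l l\,e^{\rho l}\|P_l\xi\|_2\le\frac{C}{e\sigma}\|\xi\|_{(\rho+\sigma)} .
\]
So $\delta$ extends by continuity to a *-derivation of $\cA(F)$ with $\tau\circ\delta=0$. Applying the estimate $k$ times with $\sigma=\rho/2k$, and using $k^k\le e^kk!$, we obtain
\[
\|\delta^k\xi\|_{(\rho/2)}\le k!\,(2C/\rho)^k\|\xi\|_{(\rho)}\qquad(0<\rho\le\rho_0).
\]
Hence $\alpha_t:=\sum_kt^k\delta^k/k!$ is a bounded map $\cA_\rho\to\cA_{\rho/2}$ for $|t|<\rho/2C$.

For $|t|<\rho_0/2C$, the map $\alpha_t$ is a trace-preserving unital *-homomorphism on $\Cz F$, so it extends to an isometric endomorphism of $\Cr(F)$. For $|t|<\rho_0/4C$, this extension agrees with the series on $\cA_{\rho_0/2}$, by continuity. If $|s|,|t|<\rho_0/4C$ and $\xi\in\Cz F$, then the double series for $\alpha_s\alpha_t(\xi)$ converges absolutely and sums to $\alpha_{s+t}(\xi)$. Thus these maps are automorphisms, and they extend to a one-parameter group with the stated derivative.

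Finally, $\delta'$ extends $\delta$ on $\cA(F)$ by continuity, so the two series agree on $\Cz F$ for small $t$.
\end{proof}

Let $\Gamma$ be a free group with finite basis $X$. A \emph{cocycle} on $\Gamma$ is a map $D$ to a left $\Gamma$-module with $D_{gh}=D_g+gD_h$. Its values on $X$ are arbitrary, and $D_g=\sum_{x\in X}(\partial_xg)D_x$. The Fox derivative $\partial_xg\in\Zz\Gamma$ is the sum of the $p\in\Gamma$ for which the edge $(p,px)$ lies on the geodesic $[1,g]$ in the Cayley tree, with signs given by the orientation. A cocycle is \emph{analytic} if it takes values in $\cA_\Rz(\Gamma)$.

\begin{proposition}\label{prop:cocycleflow}
Let $\Gamma$ and $E$ be finitely generated free groups. Let $D$ be an analytic cocycle on $\Gamma$ that vanishes on a subgroup $B$. Let $S=S^*$ be either
\begin{enumerate}
\item[(a)] an element of $\cA(E)$ with $\tau(S)=0$, or
\item[(b)] a finite linear combination of elements of $(B*E)\setminus B$.
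\end{enumerate}
For $\xi\in\cA_\Rz(\Gamma)$, the element $S^\xi:=\sum_{k\in\Gamma}\xi(k)\,kSk^{-1}$ lies in $\cA(\Gamma*E)$, and in case \textup{(b)} we have $\|S^\xi\|\le2\|S\|_1\|\xi\|_2$. There is an automorphism $\alpha$ of $\Cr(\Gamma*E)$ fixing $B*E$ pointwise such that, for all $g\in\Gamma$:
\begin{enumerate}
\item $\|\alpha(g)-g\|\le\|S^{D_g}\|$;
\item $\|\alpha(g)-e^{iS}g\|\le\|S^{D_g-1}\|$;
\item if $D_g=(1-g)\eta$ with $\eta\in\cA_\Rz(\Gamma)$, then $\alpha(g)=vgv^*$ for a unitary $v$ with $\|v-1\|\le\|S^\eta\|$.
\end{enumerate}
The construction is compatible with enlarging $E$, and with enlarging $\Gamma$ and extending $D$.
\end{proposition}

\begin{proof}
The map $(k,s)\mapsto ksk^{-1}$ on $\Gamma\times\operatorname{supp}S$ is injective in case (a), and is injective for each fixed $s$ in case (b). So $(P_{r'}S)^{P_r\xi}$ has degree at most $2r+r'$, and its $\ell^2$-norm is at most a constant times $\|P_r\xi\|_2\|P_{r'}S\|_2$. Thus $S^\xi$ is analytic by \eqref{eq:analytic}.

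For the norm bound, write $s\in(\Gamma*E)\setminus\Gamma$ as $gs_0g'$, where $g,g'\in\Gamma$ and $s_0$ begins and ends with letters from $E$. Let $Q$ be the projection onto the words beginning with a letter from $E$. The projections $kQk^{-1}$, $k\in\Gamma$, are pairwise orthogonal, and $s_0=Qs_0(1-Q)+s_0Q$. Accordingly $\sum_k\xi(k)ksk^{-1}$ splits into a sum whose terms have orthogonal ranges and a sum whose terms have orthogonal initial spaces. Each has norm at most $\|\xi\|_2$.

Put $\zeta_g:=S^{D_g}$ on $\Gamma$ and $\zeta:=0$ on $E$. Since $S^{g\xi}=gS^\xi g^{-1}$, this extends to a map on $\Gamma*E$ satisfying the first two conditions of Theorem~\ref{thm:flow}, and $\zeta$ vanishes on $B*E$. Every $\zeta_g$ is supported on conjugates of elements of $B*E$. Hence $\tau(\zeta_gg)=0$ unless $g$ is conjugate into $B*E$. It also vanishes in that case, because $g\mapsto\tau(\zeta_gg)$ is a class function.

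Let $\alpha_t$ be the flow of $\zeta$, and put $\alpha:=\alpha_1$. It fixes $B*E$, hence $S$, and (1) is clear. For (2), the derivative of $e^{-itS}\alpha_t(g)$ is $ie^{-itS}\alpha_t(S^{D_g-1}g)$. In (3) we have $\zeta_gg=S^\eta g-gS^\eta$. If $v_t$ solves $\dot v_t=i\alpha_t(S^\eta)v_t$ with $v_0=1$, then $v_t^*\alpha_t(g)v_t$ is constant, and we take $v:=v_1$.
\end{proof}

\begin{definition}
A \emph{malnormal family} in $\Gamma$ is a finite family $b_1,\dots,b_k$ of nontrivial cyclically reduced words, none a proper power, such that $b_i$ is not conjugate to $b_j^{\pm1}$ for $i\ne j$. Its \emph{constraint operator} is
\[
R\colon\ell^2(\Gamma)^X\oplus\ell^2(\Gamma)^k\to\ell^2(\Gamma)^k,\qquad \big((D_x)_x,(\eta_i)_i\big)\mapsto\big(D_{b_i}-(1-b_i)\eta_i\big)_i .
\]
\end{definition}

\begin{lemma}\label{lem:gap}
The operator $RR^*\in M_k(\Zz\Gamma)$ is invertible, and its inverse has entries in $\cA_\Rz(\Gamma)$.
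\end{lemma}

\begin{proof}
The second claim follows from the first by the Neumann series and Lemma~\ref{lem:analytic}. Let $J:=(\partial_xb_i)_{i,x}$. If $RR^*$ is not invertible, then there is a sequence of unit vectors $\xi=(\xi_i)_i$ with $J^*\xi\to0$ and $(1-b_i)\xi_i\to0$ for all $i$.

Fix $i,j$ and $g\in\Gamma$, with $i\ne j$ or $g\notin\langle b_i\rangle$. Then $u:=b_i$ and $v:=gb_jg^{-1}$ do not commute, so they freely generate a subgroup. Identify each right coset of $\langle u,v\rangle$ with this subgroup, and let $Q$ be the projection onto the reduced words in $u,v$ that begin with $u^{\pm1}$. The projections $u^l(1-Q)u^{-l}$, $l\in\Zz$, are pairwise orthogonal, and $\xi_i$ is asymptotically $u$-invariant. Hence $(1-Q)\xi_i\to0$. Likewise, the projections $v^lQv^{-l}$ are pairwise orthogonal, so $Qg\xi_j\to0$. Thus $\langle g\xi_j,\xi_i\rangle\to0$.

The coefficient of $g$ in $(JJ^*)_{ii}$ is the signed number of edges shared by $[1,b_i]$ and $g[1,b_i]$. For $g=1$ it is the length $|b_i|$. For $g=b_i^l$ with $l\ne0$ it is zero, because $b_i$ is cyclically reduced. Therefore $\|J^*\xi\|^2=\sum_i|b_i|\,\|\xi_i\|_2^2+o(1)\ge1+o(1)$, a contradiction.
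\end{proof}

So $R$ has the right inverse $R^*(RR^*)^{-1}$ over $\cA_\Rz(\Gamma)$. Replacing $D_g$ by $D_g-(1-g)\eta_j$ and each $\eta_i$ by $\eta_i-\eta_j$ does not change the value of $R$. Hence, for each $j$, there is an analytic cocycle $D$ with
\begin{equation}\label{eq:exact}
D_{b_j}=1\qquad\text{and}\qquad D_{b_i}\in(1-b_i)\cA_\Rz(\Gamma)\quad(i\ne j).
\end{equation}

For a group $H$, let $H^\circ$ be the subgroup generated by the groups $[E,E]$, where $E$ runs through the finitely generated free subgroups of $H$.

\begin{proposition}\label{prop:twist}
Let $b_1,\dots,b_k$ be a malnormal family in $\Gamma$, let $H_1,\dots,H_k$ be countable groups, and let $h_i\in H_i^\circ$. Then there is an automorphism $\beta$ of $\Cr(\Gamma*H_1*\cdots*H_k)$ with $\beta(b_i)\sim h_ib_i$ for all $i$.
\end{proposition}

\begin{proof}
Fix $j$. Consider the unitaries $u\in\Cr(H_j)$ for which some automorphism of $\Cr(\Gamma*H_j)$ fixes $H_j$ pointwise, sends $b_j$ to $ub_j$, and sends every other $b_i$ to a unitary conjugate of itself. This set is closed under products. Let $E\subseteq H_j$ be finitely generated and free, and let $S$ be as in Proposition~\ref{prop:cocycleflow}(a). That proposition, applied to the cocycle \eqref{eq:exact}, gives an automorphism of $\Cr(\Gamma*E)$, which we extend by the identity on $H_j$. This shows that $e^{iS}$ belongs to our set. By Lemma~\ref{lem:analytic}, so does $h_j$. Let $\beta_j$ be a corresponding automorphism.

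Suppose that $\beta$ is an automorphism of $\Cr(\Gamma*H_1*\cdots*H_{j-1})$ with $\beta(b_i)\sim h_ib_i$ for $i<j$ and $\beta(b_i)\sim b_i$ for $i\ge j$. Write $\beta(b_j)=vb_jv^*$. Extend $\beta$ by $\Ad v$ on $H_j$, and extend $\beta_j$ by the identity on $H_1,\dots,H_{j-1}$. Then $\beta\beta_j(b_j)=vh_jb_jv^*$, and $\beta\beta_j(b_i)\sim\beta(b_i)$ for $i\ne j$. The result follows by induction.
\end{proof}

\section{Absorption of an acyclic free factor}\label{sec:absorb}

\begin{definition}
Let $A$ be the group with generators $y_\sigma$, indexed by the finite binary strings $\sigma$, and relations $y_\sigma=[y_{\sigma0},y_{\sigma1}]$. Its \emph{root} is $y:=y_\emptyset$.
\end{definition}

This is the minimal grope group. It is the increasing union of the free groups $A(l)$ with bases $\{y_\sigma:|\sigma|=l\}$. For each $l$, it is also the free product of the subgroups $A^\sigma\cong A$ with $|\sigma|=l$, where $A^\sigma$ is generated by all $y_{\sigma\omega}$. In particular, $A\cong A*A$. The root lies in $A^\circ$, and yet it can be moved like a free generator:

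\begin{proposition}\label{prop:root}
For every countable group $H$ and $h\in H^\circ$, there is an automorphism of $\Cr(A*H)$ that fixes $H$ pointwise and sends $y$ to $hy$.
\end{proposition}

\begin{proof}
By \eqref{eq:exact}, there is an analytic cocycle $D^\sigma$ on $\langle y_{\sigma0},y_{\sigma1}\rangle$ with value $1$ at $y_\sigma$. Put $D_y:=1$, and define recursively
\[
D_{y_{\sigma j}}:=D^\sigma_{y_{\sigma j}}\,D_{y_\sigma}\qquad(j=0,1).
\]
This gives an analytic cocycle on each $A(l)$, and each extends the previous one. Let $E\subseteq H$ be finitely generated and free, and let $S$ be as in Proposition~\ref{prop:cocycleflow}(a). That proposition gives compatible automorphisms of the algebras $\Cr(A(l)*E)$. Their limit is an automorphism of $\Cr(A*E)$ that fixes $E$ and sends $y$ to $e^{iS}y$. Extend it by the identity on $H$, and compose such automorphisms using Lemma~\ref{lem:analytic}.
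\end{proof}

For the rest of this section, $\Gamma$ is free of finite rank at least two, with basis $X$. We fix a nonempty malnormal family $b_1,\dots,b_k$ in $\Gamma$ and put $b:=b_1$.

\begin{lemma}\label{lem:long}
There are $w_m\in\Gamma$, analytic cocycles $D^m$, and $\eta_i^m\in\cA_\Rz(\Gamma)$ such that $D^m_b=0$ and $D^m_{b_i}=(1-b_i)\eta_i^m$ for all $i$, and such that, as $m\to\infty$,
\[
\|D^m_x\|_2\to0\quad(x\in X),\qquad\|\eta_i^m\|_2\to0,\qquad\|D^m_{w_m}-1\|_2\to0 .
\]
\end{lemma}

\begin{proof}
Choose distinct $a,a'\in X$ such that $a'^{\pm1}$ occurs in $b$. Then $\partial_{a'}b\ne0$, and $a,b$ freely generate a subgroup. Put
\[
p_0:=1,\qquad p_j:=ab^{m}ab^{m^2}\cdots ab^{m^j},\qquad w_m:=p_m,\qquad T_m:=p_0+\dots+p_{m-1}.
\]
The moment $\tau((T_m^*T_m)^q)$ counts the solutions of $p_{i_1}^{-1}p_{j_1}\cdots p_{i_q}^{-1}p_{j_q}=1$. Let $m>q$. Taking the exponent sum of $b$ gives
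\[
\sum_{l\ge1}m^l\big(\#\{s:j_s\ge l\}-\#\{s:i_s\ge l\}\big)=0 .
\]
All coefficients must vanish, so $(j_s)$ is a permutation of $(i_s)$. In particular, only $O(m^{q-1})$ solutions have $|i_s-i_t|\le1$ for some $s\ne t$.

In the other cases, list the $i_s$ in increasing order, and consider the elements $p_i^{-1}p_j=ab^{m^{i+1}}\cdots ab^{m^j}$ for consecutive members $i<j$ of the list. Each contains at least two letters $a$. In a reduced product of these elements and their inverses, only the first $a$ of each can cancel, because the exponents of $b$ are distinct. So they are free. Hence the equation holds exactly when it holds with the $p_i$ replaced by free generators, that is, when equal indices form a non-crossing pairing. It follows that $m^{-q}\tau((T_m^*T_m)^q)$ converges to the $q$th Catalan number. The spectral distribution of $T_m^*T_m/m$ therefore converges weakly to the Marchenko--Pastur law on $[0,4]$, which has no atoms.

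Let $\cU$ be the algebra of operators affiliated with $L(\Gamma)$. Multiplication in $\cU$ is continuous for convergence in measure \cite{Nel}, and every nonzero element of $\Cz\Gamma$ is invertible in $\cU$ \cite{Lin}. By the previous paragraph, $T_m^{-1}\to0$ in measure. Define a cocycle $\bar D\colon\Gamma\to\cU$ by
\[
\bar D_a:=1,\qquad \bar D_{a'}:=-(\partial_{a'}b)^{-1}\partial_ab,\qquad \bar D_x:=0\quad(x\in X\setminus\{a,a'\}),
\]
and put $\bar\eta_i:=(1-b_i)^{-1}\bar D_{b_i}$. Then $\bar D_b=0$, and so $\bar D_{w_m}=T_m$. The finitely many sequences $\bar D_xT_m^{-1}$ and $\bar\eta_iT_m^{-1}$ tend to zero in measure. So there are projections $e_m\in L(\Gamma)$ with $\tau(e_m)\to1$ such that
\[
D^m_x:=\bar D_xT_m^{-1}e_m\qquad\text{and}\qquad\eta_i^m:=\bar\eta_iT_m^{-1}e_m
\]
are bounded and tend to zero in norm. They form an element of $\ker R$, and $D^m_{w_m}=e_m$.

Taking real parts of all coefficients preserves membership in $\ker R$ and the three required limits. By Lemma~\ref{lem:gap}, the projection $1-R^*(RR^*)^{-1}R$ onto $\ker R$ has entries in $\cA_\Rz(\Gamma)$. So for each $m$ we can approximate our element arbitrarily well by an element of $\ker R$ with entries in $\cA_\Rz(\Gamma)$. Finally, subtract the coboundary $g\mapsto(1-g)\eta_1^m$ to make $D_b^m=0$, and replace each $\eta_i^m$ by $\eta_i^m-\eta_1^m$. This changes each value by at most $2\|\eta_1^m\|_2$.
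\end{proof}

\begin{lemma}\label{lem:conj}
Let $E$ be a finitely generated free group, and let $1\ne g\in[E,E]$. There is a unitary $v\in C^*(b)$ such that $g$ is a norm limit of elements $u^*vu$ with $u\in U_0(\Cr(\langle b\rangle*E))$.
\end{lemma}

\begin{proof}
Write $\approx$ for approximate conjugacy by elements of $U_0$. We claim that $e^{iS}w\approx w$ whenever $S=S^*$ has trace zero and $w$ is a Haar unitary free from $S$. Indeed, $w_t:=e^{itS}w$ is again a Haar unitary free from $S$. So the elements $S_{t,l}:=w_t^lSw_t^{-l}$, $l\in\Zz$, are free, and Voiculescu's inequality \cite{V1} gives $\|\sum_{l=1}^NS_{t,l}\|\le3\sqrt N\|S\|$. Put $Z_t:=\sum_{l=0}^{N-1}(1-l/N)S_{t,l}$, and solve $\dot u_t=iZ_tu_t$ with $u_0=1$. Then
\[
\Big\|\frac d{dt}u_t^*w_tu_t\Big\|=\|S-Z_t+w_tZ_tw_t^*\|=\Big\|\frac1N\sum_{l=1}^NS_{t,l}\Big\|\le\frac{3\|S\|}{\sqrt N},
\]
which proves the claim.

Let $S_0\in C^*(b)$ be the function $e^{i\theta}\mapsto2|\theta|-\pi$, $|\theta|\le\pi$. It has trace zero, and $v:=e^{iS_0}$ is a Haar unitary. Since $g$ is a Haar unitary free from $S_0$, the claim gives $vg\approx g$. On the other hand, $uv$ is a Haar unitary free from $\Cr(E)$ for every unitary $u\in\Cr(E)$. Applying the claim to each factor from Lemma~\ref{lem:analytic}(2) gives $gv\approx v$. Since $vg=v(gv)v^*$ and $v\in U_0$, we get $g\approx v$.
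\end{proof}

\begin{theorem}\label{thm:absorb}
There is an isomorphism $\Theta\colon\Cr(\Gamma)\to\Cr(\Gamma*A)$ with $\Theta(b_i)\sim b_i$ for all $i$.
\end{theorem}

\begin{proof}
Put $N:=\Cr(\Gamma)$, $M:=\Cr(\Gamma*A)$, and $P:=\Cr(\langle b\rangle*A)$. For finite $\Omega\subseteq N$ and $\eps>0$, call an automorphism of $M$ \emph{$(\Omega,\eps)$-small} if it moves each element of $\Omega$ by less than $\eps$ and conjugates each $b_i$ by a unitary within $\eps$ of $1$. Call a sequence of automorphisms \emph{small} if it is eventually $(\Omega,\eps)$-small for all $\Omega$ and $\eps$. It suffices to check this for $\Omega=X$, and small sequences form a group under termwise composition.

\emph{Step 1: moving the long words.} Let $w_m$ be as in Lemma~\ref{lem:long}. Let $\cG$ be the set of unitaries $u\in P$ for which there is a small sequence $(\beta_m)$ fixing $P$ pointwise with $\|\beta_m(w_m)-uw_m\|\to0$. This is a subgroup, and it is closed by a diagonal argument.

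Let $V$ be the linear span of $(\langle b\rangle*A)\setminus\langle b\rangle$, and let $S=S^*\in V$. Apply Proposition~\ref{prop:cocycleflow}(b) to $D^m$, with $B=\langle b\rangle$ and $E=A(l)$ for all large $l$. This gives automorphisms of $M$, and by Lemma~\ref{lem:long} they show that $e^{iS}\in\cG$.

By the Lie product formulas, $\{S=S^*\in P:e^{i\Rz S}\subseteq\cG\}$ is a closed real subspace stable under $(S,S')\mapsto i(SS'-S'S)$. Its complex span contains $V$, and hence also
\[
b^j=\big((b^jy)y^{-1}-y^{-1}(b^jy)\big)+y^{-1}b^jy\qquad(j\ne0).
\]
So it contains every self-adjoint element of $P$ with trace zero. Thus every element of $U_0(P)$ has a scalar multiple in $\cG$.

\emph{Step 2: reaching one generator.} Fix $\Omega$, $\eps$, and a string $\sigma$ of length $l$. By Lemma~\ref{lem:conj} and Step~1, there are unitaries $v\in C^*(b)$ and $u\in\cG$ with $\|u^*vu-y_\sigma\|<\eps$. Let $(\beta_m)$ be a sequence associated with $u$. Let $\gamma_m$ be the automorphism of $\Gamma*A$ that equals $\Ad w_m$ on $A^\sigma$ and fixes $\Gamma$ and the other $A^{\sigma'}$ with $|\sigma'|=l$. Then $(\gamma_m\beta_m)$ is small. Moreover, $f:=w_m^{-1}vw_m$ lies in $N$, and for large $m$,
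\[
\|\gamma_m\beta_m(f)-y_\sigma\|=\|\beta_m(w_m)^*v\,\beta_m(w_m)-w_m^{-1}y_\sigma w_m\|<\eps .
\]
So some $(\Omega,\eps)$-small automorphism carries a unitary of $N$ to within $\eps$ of $y_\sigma$, and fixes the other generators of $A(l)$.

\emph{Step 3: reaching a finite set.} List the strings of length $l$ as $\sigma_1,\dots,\sigma_L$. Apply Step~2 to them in turn, obtaining automorphisms $\alpha_j$ and unitaries $f_j\in N$, where $\alpha_j$ is $(\Omega\cup X\cup\{f_1,\dots,f_{j-1}\},\eps/L)$-small and $\|\alpha_j(f_j)-y_{\sigma_j}\|<\eps/L$. Then $\alpha:=\alpha_1\cdots\alpha_L$ is $(\Omega\cup X,\eps)$-small. Since $\alpha_1,\dots,\alpha_{j-1}$ fix $y_{\sigma_j}$, we also have $\|\alpha(f_j)-y_{\sigma_j}\|<\eps$. Thus every generator of $\Gamma*A(l)$ is within $\eps$ of a unitary in $\alpha(N)$. As $l$ and $\eps$ are arbitrary, we conclude that for all finite $\Omega\subseteq N$, finite $\Omega'\subseteq M$, and $\eps>0$, there is an $(\Omega,\eps)$-small $\alpha$ such that each element of $\Omega'$ is within $\eps$ of $\alpha(N)$.

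\emph{Step 4: intertwining.} Let $(z_j)$ be dense in $M$, and put $\Theta_0:=\mathrm{id}$. Using Step~3, choose recursively automorphisms $\alpha_n$ and elements $f_{n,j}\in N$, $j\le n$, with
\[
\|\alpha_n(f_{n,j})-\Theta_{n-1}^{-1}(z_j)\|<2^{-n},
\]
and put $\Theta_n:=\Theta_{n-1}\alpha_n$. Here we take $\alpha_n$ to be $(\Omega_n,2^{-n})$-small, where $\Omega_n$ consists of $X$ and all $f_{n',j}$ with $n'<n$. Then $\Theta_n|_N$ converges pointwise to a trace-preserving embedding $\Theta\colon N\to M$. It is surjective, since $\|\Theta(f_{n,j})-z_j\|\le2^{1-n}$.

Write $\alpha_n(b_i)=v_nb_iv_n^*$ with $\|v_n-1\|<2^{-n}$. Then $\Theta_n(b_i)=V_nb_iV_n^*$, where $V_0=1$ and $V_n=\Theta_{n-1}(v_n)V_{n-1}$. The sequence $(V_n)$ is Cauchy, so $\Theta(b_i)\sim b_i$.
\end{proof}

\section{K-theoretic classification}\label{sec:main}

We first treat single words. Recall from \cite{PV} that $\K_0(\Cr(F_n))=\Zz[1]$, and that $g\mapsto[g]$ identifies the abelianisation $\Zz^n$ of $F_n$ with $\K_1(\Cr(F_n))$.

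\begin{theorem}\label{thm:words}
Let $2\le n<\infty$, and let $w,w'\in F_n$ be nontrivial elements that are not proper powers. Some automorphism of $\Cr(F_n)$ sends $w$ to $w'$ if and only if the images of $w$ and $w'$ in $\Zz^n$ lie in the same $\mathrm{GL}_n(\Zz)$-orbit.
\end{theorem}

\begin{proof}
Necessity is seen in $\K_1$. For sufficiency, after applying automorphisms of $F_n$ we may assume that $w$ and $w'$ are cyclically reduced and that $h:=w^{-1}w'\in[F_n,F_n]$. Consider the orbits of the automorphism group of $\Cr(F_n*A)$. By Proposition~\ref{prop:twist}, $w$ is in the orbit of $yw$, and $w'$ is in that of $yw'$. By Proposition~\ref{prop:root}, $yw$ is in the orbit of $hyw\sim ywh=yw'$. So some automorphism $\beta$ sends $w$ to $w'$. Let $\Theta$ and $\Theta'$ be the isomorphisms of Theorem~\ref{thm:absorb} for the families $\{w\}$ and $\{w'\}$. Then $\Theta'^{-1}\beta\Theta(w)\sim w'$, and we compose with an inner automorphism.
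\end{proof}

\begin{definition}
Let $F$ be free of finite rank $n\ge1$, and let $\mathbf r=(r_1,\dots,r_m)\in F^m$. Let $A_i,A_i'$ be copies of $A$ with roots $z_i,z_i'$. We let $\Pi(F,\mathbf r)$ be the quotient of
\[
F*A*A_1*A_1'*\cdots*A_m*A_m'
\]
by the relations $r_i=z_iz_i'$ for $1\le i\le m$.
\end{definition}

\begin{lemma}\label{lem:model}
The isomorphism class of $\Cr(\Pi(F,\mathbf r))$ depends only on $n-m$ and on the abelianisation of $F/\langle\!\langle\mathbf r\rangle\!\rangle$.
\end{lemma}

\begin{proof}
Fix $i$, and let $H$ be the group defined in the same way with the index $i$ omitted. Then $\Pi(F,\mathbf r)$ is the amalgam of $H*A_i$ and $A_i'$ in which the elements $z_i^{-1}r_i$ and $z_i'$, both of infinite order, are identified. By induction, $F$ and all $A_j,A_j'$ with $j\ne i$ embed in $H$. Hence $H^\circ$ contains $[F,F]$, and it contains $r_j=z_jz_j'$ for $j\ne i$.

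For $h\in H^\circ$, Proposition~\ref{prop:root} gives an automorphism of $\Cr(H*A_i)$ that sends $z_i^{-1}r_i$ to $z_i^{-1}hr_i$. By Lemma~\ref{lem:graph}, we may therefore multiply $r_i$ by an element of $[F,F]$, or by $r_j^{\pm1}$, without changing the C*-algebra. So the algebra depends only on the $m\times n$ matrix of exponent sums, and it is unchanged by row operations in $\mathrm{SL}_m(\Zz)$. Changes of basis in $F$ realise all column operations in $\mathrm{GL}_n(\Zz)$.

Using the Smith normal form, we may assume that $F$ has a basis $x_1,\dots,x_n$ with $r_i=x_i^{d_i}$ for $i\le s$ and $r_i=1$ for $i>s$, where $d_1\mid\cdots\mid d_s$ are positive. Then $\Pi(F,\mathbf r)$ is the free product of $A$, a free group of rank $n-s$, the groups $\langle x_i,A_i,A_i'\mid x_i^{d_i}=z_iz_i'\rangle$ for $i\le s$, and the $m-s$ groups $\langle A_i,A_i'\mid z_iz_i'=1\rangle$. A factor with $d_i=1$ is $A*A$, and it is absorbed by $A$. The abelianisation of $F/\langle\!\langle\mathbf r\rangle\!\rangle$ determines $n-s$ and the $d_i>1$, and then $n-m$ determines $m-s$.
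\end{proof}

\begin{proposition}\label{prop:reduce}
Every $G\in\cC$ satisfies $\Cr(G)\cong\Cr(G*A)$. Moreover, it has a presentation $F/\langle\!\langle\mathbf r\rangle\!\rangle$ with $n-m=1-\chi(G)$ such that $\Cr(G)\cong\Cr(\Pi(F,\mathbf r))$. Here $\chi$ is the Euler characteristic.
\end{proposition}

\begin{proof}
Fix a splitting of $G$ as in the definition of $\cC$. After conjugating the edge embeddings, we can choose a malnormal family in each vertex group $G_v$ such that the image of each nontrivial incident edge group is generated by a power of a member. Let $\Delta$ be the graph of infinite cyclic groups whose vertex groups are the $\langle b\rangle$, for all members $b$ of these families, and whose edges are the edges of the splitting with nontrivial group.

Let $Z$ be the fundamental group of a component of $\Delta$, based at $b$. Reduced paths in $\Delta$ remain reduced in the original graph of groups, so $Z$ embeds in $G$. It commensurates $\langle b\rangle$. Since $G$ is torsion-free and hyperbolic, $Z$ is infinite cyclic, and $\langle b\rangle$ has finite index in it. Hence $Z$ fixes a vertex of its Bass--Serre tree. It follows that the component is a tree with a top vertex, and that every other vertex group equals the group of the edge leading towards the top. For a non-top vertex $b$, let $b^+$ be its neighbour in that direction.

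Let $F$ be the free product of the $G_v$ and the free group on the edges outside a maximal tree of the original graph. Then $G$ is the quotient of $F$ by one relation for each non-top $b$, of the form
\[
t_b\,b\,t_b^{-1}=(b^+)^{q_b}.
\]
Here $q_b\ne0$, and $t_b$ is trivial, an edge letter, or the inverse of one. Counting vertices and edges gives $n-m=1-\chi(G)$, where $n$ is the rank of $F$ and $m$ is the number of relations.

If all $G_v$ are cyclic or trivial, then this description shows that $G$ is free, and we use the splitting with one vertex instead. So we may assume that some $G_v$ has rank at least two. Apply Theorem~\ref{thm:absorb} at this vertex, using a basis element if its family is empty. By Lemma~\ref{lem:graph}, $\Cr(G)\cong\Cr(G*A)$.

Since $A$ is the free product of $2m+1$ copies of itself, $G*A$ is obtained from our graph of groups as follows: for each non-top $b$, adjoin a free factor $A_b*A_b'$ to the vertex group containing $b$, and adjoin one more free factor $A$ to some vertex group. Put $h_b:=z_bz_b'$ for non-top $b$, and $h_b:=1$ otherwise. By Proposition~\ref{prop:twist}, each enlarged vertex algebra has an automorphism sending each member $b$ to a unitary conjugate of $h_bb$. By Lemma~\ref{lem:graph}, the C*-algebra is unchanged if we replace the relations by
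\[
t_b\,h_bb\,t_b^{-1}=(h_{b^+}b^+)^{q_b}.
\]
Define $r_b\in F$ recursively by $r_b:=1$ for top vertices and $r_b:=t_b^{-1}(r_{b^+}b^+)^{q_b}t_bb^{-1}$ otherwise. Let $\mathbf r$ list the $r_b$ for non-top $b$. The new relations are equivalent to $h_b=r_b$, so they define $\Pi(F,\mathbf r)$. Killing all copies of $A$ shows that $G=F/\langle\!\langle\mathbf r\rangle\!\rangle$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $G$ and $G'$ be non-cyclic word-hyperbolic groups that are fundamental groups of finite graphs of finitely generated free groups with trivial or infinite cyclic edge groups. The following are equivalent:
\begin{enumerate}
\item $\Cr(G)\cong\Cr(G')$;
\item $\K_i(\Cr(G))\cong\K_i(\Cr(G'))$ for $i=0,1$;
\item $H_i(G,\Zz)\cong H_i(G',\Zz)$ for $i=1,2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). Pimsner's six-term exact sequence \cite{Pim} has the form
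\[
\cdots\to\bigoplus_e\K_i(\Cr(G_e))\to\bigoplus_v\K_i(\Cr(G_v))\to\K_i(\Cr(G))\to\bigoplus_e\K_{i-1}(\Cr(G_e))\to\cdots,
\]
where the first map is the difference of the maps induced by the two edge embeddings. For $i=0$, this map is the cellular boundary map of the underlying graph $Y$. For $i=1$, it is the corresponding map $d\colon\bigoplus_eH_1(G_e,\Zz)\to\bigoplus_vH_1(G_v,\Zz)$. Both kernels are free abelian. Comparing with the Mayer--Vietoris sequence in group homology, we obtain
\[
\K_0(\Cr(G))\cong\Zz\oplus\ker d\cong\Zz\oplus H_2(G,\Zz),\qquad
\K_1(\Cr(G))\cong\operatorname{coker}d\oplus H_1(Y,\Zz)\cong H_1(G,\Zz).
\]
These groups are finitely generated, so (2) implies (3).

The homology of $G$ vanishes above degree two. So (3) implies that $G$ and $G'$ have the same abelianisation and the same Euler characteristic. Now (1) follows from Proposition~\ref{prop:reduce} and Lemma~\ref{lem:model}.
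\end{proof}

\begin{corollary}\label{cor:main}
No group in $\cC$ is C*-superrigid. Moreover, let $\Gamma$ be a free group of finite rank at least two, or the fundamental group of a closed orientable surface of genus at least two. Then there are infinitely many pairwise non-isomorphic torsion-free hyperbolic one-relator groups $G$ with $\Cr(G)\cong\Cr(\Gamma)$. In particular, this holds for every torsion-free lattice in $\mathrm{PSL}_2(\Rz)$.
\end{corollary}

\begin{proof}
The first claim follows from Proposition~\ref{prop:reduce}, since $A$ is not finitely generated. For $\Gamma=F_n$ and $\Gamma=\pi_1\Sigma_g$, respectively, consider the groups
\begin{align*}
&\langle a,b,c,x_3,\dots,x_n\mid a^pb^qc^r\rangle &&(p,q,r\ge2,\ \gcd(p,q,r)=1),\\
&\langle a_1,b_1,\dots,a_g,b_g\mid[a_1^p,b_1][a_2,b_2]\cdots[a_g,b_g]\rangle &&(p\ge1).
\end{align*}
Each is an amalgam of two free groups over a cyclic subgroup that is maximal cyclic in one factor, namely $\langle a^pb^q\rangle$ or $\langle[a_1^p,b_1]\rangle$. Such amalgams are torsion-free, and they are hyperbolic by \cite{BF}. These groups have the homology of $\Gamma$, so Theorem~\ref{thm:main} applies.

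To tell them apart, let $d$ be the number of generators, which is constant in each family. Consider the set of $\psi\in\mathrm{Hom}(G,\Cz^*)$ for which the space of cocycles $G\to\Cz_\psi$ has dimension $d$. Its number of connected components is an invariant of $G$. This set is the common zero set of the Fox derivatives of the relator.

In the first family, it consists of the $\psi$ for which $\psi(a)$, $\psi(b)$, $\psi(c)$ are $p$th, $q$th, $r$th roots of unity different from $1$. So it has $(p-1)(q-1)(r-1)$ components. In the second family, it consists of the trivial character and the $\psi$ for which $\psi(a_1)\ne1$ is a $p$th root of unity and $\psi(a_j)=\psi(b_j)=1$ for $j\ge2$. So it has $p$ components.
\end{proof}

\begin{remark}
Among torsion-free hyperbolic groups, the reduced C*-algebra detects neither freeness nor the number of ends: the one-ended group $\pi_1\Sigma_3$ and the free product $\pi_1\Sigma_2*F_2$ both lie in $\cC$ and have the same homology. Hyperbolicity cannot simply be dropped from Theorem~\ref{thm:main}. The groups $\langle a,t\mid tat^{-1}=a^2\rangle$ and $\langle a,b\mid a^2=b^3\rangle$ are graphs of cyclic groups with the same homology, but only the first is amenable, so only the first has a nuclear reduced C*-algebra.
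\end{remark}

\begin{thebibliography}{99}

\bibitem{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992), 85--101; addendum and correction, 43 (1996), 783--788.

\bibitem{BT1} C. Bruce and T. Takeishi, \emph{Constructing number field isomorphisms from *-isomorphisms of certain crossed product C*-algebras}, arXiv:2203.08690.

\bibitem{BT2} C. Bruce and T. Takeishi, \emph{On the C*-algebra associated with the full adele ring of a number field}, J. Noncommut. Geom. 19 (2025), 383--399.

\bibitem{CI} I. Chifan and A. Ioana, \emph{Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. 329 (2018), 819--850.

\bibitem{CHS} J. Curda, S. Hua, and R. Slutsky, \emph{C*-algebras constructed using acyclic groups}, arXiv:2611.21817.

\bibitem{DHR} K. Dykema, U. Haagerup, and M. R{\o}rdam, \emph{The stable rank of some free product C*-algebras}, Duke Math. J. 90 (1997), 95--121.

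\bibitem{ER} C. Eckhardt and S. Raum, \emph{C*-superrigidity of 2-step nilpotent groups}, Adv. Math. 338 (2018), 175--195.

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. 197 (2014), 613--661.

\bibitem{Haa} U. Haagerup, \emph{An example of a non nuclear C*-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem{dlHS} P. de la Harpe and G. Skandalis, \emph{D\'eterminant associ\'e \`a une trace sur une alg\`ebre de Banach}, Ann. Inst. Fourier 34 (1984), 241--260.

\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.

\bibitem{Lin} P. A. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993), 561--576.

\bibitem{Nel} E. Nelson, \emph{Notes on non-commutative integration}, J. Funct. Anal. 15 (1974), 103--116.

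\bibitem{Om} T. Omland, \emph{Free nilpotent groups are C*-superrigid}, arXiv:1803.10208.

\bibitem{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 2026, github.com/openai/math.

\bibitem{Pim} M. Pimsner, \emph{KK-groups of crossed products by groups acting on trees}, Invent. Math. 86 (1986), 603--634.

\bibitem{PV} M. Pimsner and D. Voiculescu, \emph{K-groups of reduced crossed products by free groups}, J. Operator Theory 8 (1982), 131--156.

\bibitem{Rie} M. A. Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory 17 (1987), 237--254.

\bibitem{Sch} S. Scheinberg, \emph{Homeomorphism and isomorphism of abelian groups}, Canad. J. Math. 26 (1974), 1515--1519.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{V1} D. Voiculescu, \emph{Addition of certain non-commuting random variables}, J. Funct. Anal. 66 (1986), 323--346.

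\bibitem{V2} D. Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not. (2002), no.~6, 299--332.

\end{thebibliography}

\end{document}
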